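\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage{tikz}

\title{The distortion spectrum of subgroups of CAT($-1$) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\disto}[2]{\delta_{#1}^{#2}}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\spc}{\mathrm{sp}}

\begin{document}

\begin{abstract}
We characterize the logarithms of the distortion functions of finitely
generated subgroups of hyperbolic groups, and show that all of them occur in
2-dimensional CAT($-1$) groups. Free subgroups of such groups realize the space
functions of all deterministic Turing machines in this way. We deduce exactly
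which functions $\exp^j(n^\alpha)$ are distortion functions, and we obtain a free
subgroup with undecidable membership problem and with distortion higher than
any computable function.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to determine how distorted a subgroup of a hyperbolic group can be,
and to realize the possibilities in fundamental groups of compact locally
CAT($-1$) $2$-complexes. We show that the logarithms of the distortion functions
of distorted finitely generated subgroups of hyperbolic groups are exactly the
cost functions of a simple model of computation, and that all of them occur in
$2$-dimensional CAT($-1$) groups (Theorem~\ref{classify}). The space function of
every deterministic Turing machine arises from a \emph{free} subgroup of such a
group (Theorem~\ref{space}). Two consequences are as follows.
\begin{itemize}
\item For real $\alpha\geq 1$, the function $2^{n^\alpha}$ is the distortion of
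a subgroup of a hyperbolic group if and only if $\alpha$ can be computed to
within $1/k$ in space $2^{O(k)}$. It is then the distortion of a free subgroup of a
$2$-dimensional CAT($-1$) group. There is a similar criterion for iterated
exponentials of $n^\alpha$ (Theorem~\ref{exponents}).
\item Some free subgroup of a $2$-dimensional CAT($-1$) group has undecidable
membership problem, and is at least as distorted as every finitely generated
subgroup of every finitely presented group (Theorem~\ref{largest}).
\end{itemize}

Mitra \cite{mitra} found free subgroups of hyperbolic groups with iterated
exponential and higher distortion, and asked in \cite{survey} whether
$\exp(s(n))$ is the distortion of a hyperbolic subgroup for every increasing $s$.
Barnard, Brady and Dani \cite{BBD} gave $2$-dimensional CAT($-1$) versions of his
examples. Brady, Dison and Riley \cite{BDR} reached Ackermannian distortion,
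and remarked that they knew of no more distorted free subgroup of a hyperbolic
group. Dani and Riley \cite{DR1} realized $\exp^j(n^{p/q})$ by free subgroups, for
integers $p>q>0$, and proposed emulating general machines in hyperbolic groups.
More is known for the kernels in the Rips construction \cite{rips}, but these
are not finitely presentable. They can have undecidable membership problem, and
Dani and Riley \cite{DR2} recently used them to realize $2^{T(n)^3}$ for time
functions $T$ with $T^3$ superadditive, and $2^{n^\beta}$ for suitably computable
$\beta\geq 3$. Our results replace these kernels by free groups, remove the cube,
and supply a converse. Outside the hyperbolic setting, Kazachkov \cite{kaz} has
found free subgroups with undecidable membership problem in right-angled Artin
groups defined by cycles.

The metrics on our groups come from Wise's long words and right-angled pentagons
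\cite{wise}, and our first family of relators is a variant of the building block
of \cite{BBD}. Machine instructions commute with tape letters up to auxiliary
``noise'' letters, as in Boone's group \cite{boone}, and the noise passes tape
letters in one direction only, as in \cite{DR1}. We control the subgroup by
exhibiting an infinite $2$-complex which carries it and has no missing shells, in
the sense of \cite{MPW}. The converse is related to Lohrey's theorem \cite{lohrey}
that membership for acyclic automata over a hyperbolic group lies in the
complexity class LOGCFL. The classification as a whole is an analogue of the
description of Dehn functions in \cite{SBR}.

Two points remain open. We characterize the distortion itself, and not just
its logarithm, only for the regular functions defined below. Also, we do not
know whether free subgroups realize every function in the classification. They
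do so after the logarithm is squared (Corollary~\ref{square}), and squaring has no
effect on functions such as $\exp^2(n^\alpha)$.

For finitely generated groups $H\subset G$ with word lengths $|\cdot|_H$ and
$|\cdot|_G$, the \emph{distortion} is
\[
\disto HG(n)=\max\{|g|_H \mid g\in H,\ |g|_G\leq n\}.
\]
We write $\phi\preceq\psi$ if $\phi(n)\leq C\psi(Cn+C)+Cn+C$ for some $C$ and all
$n$, and $\phi\simeq\psi$ if $\phi\preceq\psi\preceq\phi$. The subgroup is
\emph{distorted} if $\disto HG(n)\not\simeq n$; for hyperbolic $G$ this means that
$H$ is not quasiconvex. Exponentials and logarithms are to base $2$, and $\exp^j$
and $\log^j$ denote their $j$-fold iterates. For non-decreasing functions we write
$s\asymp s'$ if, for some $C$ and all large $n$, both $s(n)\leq Cs'(Cn)$ and
$s'(n)\leq Cs(Cn)$. A non-decreasing function $s$ is \emph{regular} if, for some $C$
and all large $n$, both $s(n)\geq n$ and $s(Cn)\geq 2s(n)$. For such functions a
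constant factor can be moved into the argument, so
\begin{equation}\label{regular}
\disto HG\simeq\exp(s)\iff \log\disto HG\asymp s \qquad\text{when $s$ is regular.}
\end{equation}
Our reference for CAT($-1$) and hyperbolic spaces is \cite{BH}. We use
\cite[III.H.1.6]{BH} several times: if triangles are $\kappa$-slim and a path of
length $N\geq1$ has the same endpoints as a geodesic, then
\begin{equation}\label{logbound}
\text{each point of the geodesic lies within $\kappa\log N+1$ of the path.}
\end{equation}

\section{The building blocks}

We begin with the model of computation. It is an exponential-scale version of the
semi-unbounded circuits which characterize LOGCFL \cite{ven}. The empty word is
denoted by $\eps$.

\begin{defn}\label{system}
A \emph{system} $\cR$ consists of a finite alphabet $\Sigma$, a set of words in
$\Sigma$ called \emph{targets}, and a set of triples $(u_0,u_1,u_2)$ of words with
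$u_0\neq\eps$, called \emph{rules}. Both sets must be decidable in linear space by
deterministic Turing machines. We call $u_0$ the \emph{conclusion} of the rule and
$u_1,u_2$ its \emph{premises}.

A \emph{derivation} of $u$ is a finite ordered binary tree labelled by words, with
root $u$ and all leaves $\eps$, in which every other vertex forms a rule with its two
children. Its \emph{width} is the greatest length of a label, and its \emph{cost}
is the larger of its height and its width. Let $c(u)$ be the least cost of a
derivation of $u$. The \emph{cost function} of $\cR$ is
\[
s_\cR(n)=\max\bigl(\{n\}\cup\{c(u)\mid u\text{ is a derivable target},\ |u|\leq n\}\bigr).
\]
The system is \emph{unambiguous} if no word has two derivations.
\end{defn}

\begin{lem}\label{normal}
Without changing $s_\cR$ up to $\asymp$, and preserving unambiguity, we may assume
that targets are non-empty and are never premises, and that $c(u)\leq 2|u|$ for each
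derivable word $u$ which is not a target.
\end{lem}

\begin{proof}
Add letters $\#,\$,*$ and put $[u,h,k]=u\#^h\$^k$, so that $[\eps,0,0]=\eps$.
Replace each rule $(u_0,u_1,u_2)$ by all the rules
\[
\bigl([u_0,\,1+\max(h_1,h_2),\,\max(|u_0|,k_1,k_2)],\ [u_1,h_1,k_1],\ [u_2,h_2,k_2]\bigr).
\]
Derivations of $[u,h,k]$ correspond bijectively to old derivations of $u$ with
height $h$ and width $k$, and have cost at most $h+2k$. For each old target $u$ add
the rules $(*u,[u,h,k],\eps)$, and let the words $*u$ be the new targets. Then $*u$
has as many derivations as $u$ had, and its cost lies between $c(u)$ and $3c(u)+1$.
\end{proof}

For the rest of this section fix a system $\cR$ as in Lemma~\ref{normal}. The
\emph{code} of a triple is the word $u_0{;}u_1{;}u_2{;}$, where the semicolon is a new
letter.

We check rules with a queue machine. It has a finite alphabet
$A\supset\Sigma\cup\{;\}$ and a finite set $Q$ of states, including four distinct
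states $p_0,p_1,p_2,f$. A \emph{configuration} is a pair $(w,q)\in A^*\times Q$, and its
length is $|w|$. An \emph{instruction} is a tuple $r=(q,a,v,q',A_r)$ with $q,q'\in Q$,
$a\in A$, $v\in A\cup\{\eps\}$ and $A_r\subset A$. It permits the \emph{moves}
\[
(aw,q)\longrightarrow(wv,q'),\qquad w\in A_r^*.
\]
There is at most one instruction for each pair $(q,a)$, and none with $q=f$. So the
machine is deterministic, and moves never increase length. We choose it so that
the following holds for all $w\in A^*$ and $i=0,1,2$.
\begin{itemize}
\item[(M)] The run from $(w,p_i)$ reaches the state $f$ if and only if $w$ is the
code of a rule $(u_0,u_1,u_2)$. In that case it ends at $(u_i,f)$.
\end{itemize}
Such a machine is obtained by the usual simulation. After enlarging its alphabet,
the Turing machine which recognizes codes of rules uses only the cells of its input,
and keeps a copy of the input on a second track. The instructions at $p_i$ require
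$a\in A_r=\Sigma\cup\{;\}$, so the run stops at once if $w$ contains any other
letter. From then on the queue holds the tape, read cyclically with its end cells
marked, except that the cell read last is held in the state. Two adjacent cells
are thus available at each move, and one pass through the queue simulates one step.
Upon acceptance, a last pass erases everything but $u_i$.

For a derivable word $u$, let $T_u$ be the set of configurations whose runs end at
$(u,f)$. With moves as edges, $T_u$ is a tree. Let $D$ be the disjoint union of the
$T_u$. By determinism and (M), we have:
\begin{itemize}
\item[(D1)] if one end of a move lies in $D$, then so does the other;
\item[(D2)] if $(w,p_1)$ and $(w,p_2)$ lie in $D$, then so does $(w,p_0)$.
\end{itemize}

Now define a group $G$. Its generators are the letters of $A$, a letter $x_q$ for
each state, a letter $t_r$ for each instruction, and \emph{noise} letters
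$y_1,\dots,y_m$. Its relators are as follows, where $r=(q,a,v,q',A_r)$ runs over the
instructions in (R2) and (R3):
\begin{align*}
&\text{(R1)} && b\,y_j\,b^{-1}\,W_{29} && (b\in A,\ 1\leq j\leq m),\\
&\text{(R2)} && t_r^{-1}\,W_{14}\,b\,t_r\,b^{-1}\,W_{14} && (b\in A_r),\\
&\text{(R3)} && x_q\,t_r\,v\,W_{14-|v|}\,x_{q'}^{-1}\,v^{-1}\,t_r^{-1}\,W_{14-|v|},\\
&\text{(R4)} && x_{p_1}x_{p_2}x_{p_0}^{-1}\,W_{13}\,x_{p_1}x_{p_2}\,W_{14}.
\end{align*}
Each occurrence of $W_k$ stands for a new positive word of length $k$ in the noise
letters, and no two-letter subword may occur twice among all these words. Their
total length is $29|A|m$ plus a constant. So for large $m$ they can be cut from Wise's
positive word of length $m^2$ with no repeated two-letter subword \cite{wise}.

Every relator is cyclically reduced and has length $32$. By a \emph{part of a
relator} we mean a subword of a cyclic permutation of a relator or its inverse. A
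word is \emph{Dehn-reduced} if it is freely reduced and contains no part of a relator of
length $17$.

\begin{prop}\label{block}
The presentation $2$-complex $X$ of $G$ carries a locally CAT($-1$) metric. Moreover,
\begin{enumerate}
\item the presentation satisfies $C'(1/6)$;
\item every Dehn-reduced word $\gamma$ satisfies $|\gamma|\leq 3|\gamma|_G$.
\end{enumerate}
\end{prop}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.9]
\foreach \i in {0,...,4} {\draw (\i,0)--(\i+1,0)--(\i+1,1)--(\i+0.5,1.45)--(\i,1)--cycle;}
\foreach \i in {5,...,9} {\draw (\i,1)--(\i+1,1)--(\i+1,0)--(\i+0.5,-0.45)--(\i,0)--cycle;}
\draw[line width=2pt] (0,0)--(5,0) (5,1)--(10,1);
\end{tikzpicture}
\caption{The $32$-gon, made of ten regular right-angled hyperbolic pentagons.}
\label{strip}
\end{figure}

\begin{proof}
Glue ten regular right-angled pentagons in a row as in Figure~\ref{strip}. The result
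is a $32$-gon with all angles $\pi/2$ or $\pi$. It has two opposite straight runs of
five edges, shown in bold. After a cyclic permutation, the letters of any relator
which lie outside the words $W_k$ occupy positions among $1,2,3,17,18,19$. So we may
use this $32$-gon for every $2$-cell, with those letters on the middle three edges
of the runs. Every corner which involves a non-noise letter then has angle $\pi$.

Consider an embedded cycle in the link of the only vertex of $X$. If it passes
through an end of a non-noise edge, it contains two corners of angle $\pi$.
Otherwise all its corners lie inside the words $W_k$. Such corners join the terminal
end of a noise edge to the initial end of a noise edge, and no two of them join the
same pair. So the cycle has at least four corners. In both cases its length is at
least $2\pi$, and $X$ is locally CAT($-1$) by the link condition \cite[II.5]{BH}.

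A part of a relator of length $6$ contains two consecutive letters of some
$W_k^{\pm1}$, and these determine the relator and the position in it. So pieces have
length at most $5<32/6$, which is (1).

For (2) we use Greendlinger's lemma \cite[Theorems V.4.4 and V.4.5]{LS}. It says that a
non-empty Dehn-reduced word is non-trivial in $G$. It also says that a non-empty cyclically
reduced word which is trivial in $G$, read cyclically, is a relator or its inverse,
or contains two disjoint parts of relators of length at least $27$, or contains
three disjoint parts of relators of length at least $17$.

Induct on $|\gamma|>0$, and let $\tau$ be a geodesic word with $\gamma\tau=1$. It is
non-empty and Dehn-reduced. If $\gamma\tau$ is not cyclically reduced, cancel an end
letter of $\gamma$ against one of $\tau$ and apply the inductive hypothesis. If
$\gamma\tau$ is cyclically a relator or its inverse, then $|\gamma|\leq16\leq|\tau|$.
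Otherwise, note that any part of a relator of length at least $17$ in the cyclic word
must straddle one of the two junctions of $\gamma$ and $\tau$. So there are two
disjoint parts of length at least $27$, each straddling just one junction. Either of
them consists of at most $16$ letters at one end of $\gamma$ and at least $11$
letters of $\tau$, and the rest of its relator has at most $5$ letters. Deleting
those letters from $\gamma$ leaves a word $\gamma'$ with $|\gamma'|_G\leq|\tau|-6$.
Hence $|\gamma|\leq16+3(|\tau|-6)\leq3|\tau|$.
\end{proof}

The subgroup will be carried by a $2$-complex $K$ with vertex set $A^*$ and base
vertex $\eps$. The edges of $K$ are labelled by generators of $G$. They are:
\begin{itemize}
\item an edge $b$ from $w$ to $wb$, for all $w\in A^*$ and $b\in A$;
\item a loop $y_j$ at every vertex, for every $j$;
\item an edge $t_r$ from $aw$ to $w$, for each instruction $r=(q,a,v,q',A_r)$ and each
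$w\in A_r^*$;
\item a loop $x_q$ at $w$, for each $(w,q)\in D$.
\end{itemize}
The edges of the first kind form a maximal tree. No two edges with the same label
start at the same vertex or end at the same vertex, so a path is determined by its
label and any one of its edges. We attach $2$-cells along the following closed paths:
\begin{itemize}
\item each relator (R1), read from each vertex $w$;
\item each relator (R2), read from each $w\in A_r^*$; it visits $w$, $aw$, $awb$, $wb$;
\item the relator (R3), read from $aw$, for each move $(aw,q)\to(wv,q')$ in $D$; it
reads $x_q$ at $aw$ and $x_{q'}^{-1}$ at $wv$;
\item the relator (R4), read from $w$, whenever $(w,p_1),(w,p_2)\in D$; this is
possible by (D2).
\end{itemize}
The labels define a map $K\to X$. Let $H\subset G$ be the image of $\pi_1(K,\eps)$.
The \emph{depth} of an edge, path or cell is the greatest length of one of its vertices.

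\begin{prop}\label{core}
The map $\pi_1(K,\eps)\to G$ is injective. Moreover,
\begin{enumerate}
\item every $g\in H$ is represented by a loop at $\eps$ of length at most $3|g|_G$;
\item a loop of length $N\geq1$ and depth at most $d$ whose label is trivial in $G$ can
be contracted using only cells of depth at most $d+12\log N+2$.
\end{enumerate}
\end{prop}

\begin{proof}
We claim that a path in $K$ labelled by a part of a relator of length $17$ runs along
the boundary of a $2$-cell of $K$. Up to reversing the path, there are four cases.

For (R1), the path reads a letter of $W_{29}$ at some vertex $w$, and we use the cell
at $w$.

For (R2), the two letters $t_r^{\pm1}$ are opposite in the relator. So the path reads
either the letter $t_r^{-1}$ or the whole subword $bt_rb^{-1}$. In the first case the
edge $t_r$ ends at some $w\in A_r^*$. In the second it ends at a vertex of $A_r^*$ from
which $b^{-1}$ can be read, and this has the form $wb$. In both cases we use the cell
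read from $w$.

For (R3), any $17$ consecutive letters include a letter $t_r^{\pm1}$ and one of
$x_q$, $x_{q'}^{-1}$. If the edge $t_r$ goes from $aw$ to $w$, then the path reads $x_q$
at $aw$ or $x_{q'}^{-1}$ at $wv$. By (D1) the move $(aw,q)\to(wv,q')$ lies in $D$, and we
use its cell.

For (R4), any $17$ consecutive letters include both $x_{p_1}$ and $x_{p_2}$. All the
edges of the path are loops at one vertex $w$, so there is a cell (R4) at $w$. This
proves the claim.

Thus any path can be made Dehn-reduced by a homotopy in $K$, which removes backtracks
and replaces $17$ edges of a cell by the other $15$. Injectivity and (1) now follow
from Proposition~\ref{block}(2).

For (2), put $\theta=1.06$ and give an edge of depth $k$ the weight $\theta^k$. The
depths of the edges of one cell differ by at most $2$, and $15\theta^2<17$. So the total
weight of the loop never increases during the homotopy. It starts at no more than
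$N\theta^d$. Hence every edge which appears has depth at most
$d+\log_\theta N\leq d+12\log N$, and each cell used contains such an edge.
\end{proof}

\section{Prescribed distortion}

In this section we compute the distortion of the subgroup just constructed. The idea is
that $wx_qw^{-1}$ lies in $H$ when $(w,q)\in D$, and that noise produced at depth $k$
grows exponentially in $k$ on its way to the base vertex. So a short element of $H$
whose derivation needs long words is very long in $H$.

\begin{thm}\label{realize}
For every system $\cR$ there is a $2$-dimensional CAT($-1$) group $G$ with a finitely
generated subgroup $H$ such that $\log\disto HG\asymp s_\cR$. If $\cR$ is unambiguous,
then $H$ is free.
\end{thm}

\begin{proof}
Apply Lemma~\ref{normal}, and take $G$, $K$ and $H$ from Section 2. An edge $e$ of $K$
from $w$ to $w'$ with label $z$ determines the element $wzw'^{-1}\in H$, and these
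elements generate $H$. The loops $y_j$ and $x_f$ at $\eps$ and the edges $t_r$ ending at
$\eps$ give a finite set
\[
S=\{y_j\}\cup\{x_f\}\cup\{at_r\mid r=(q,a,v,q',A_r)\}.
\]
Let $\|e\|$ be the length in $S$ of the element determined by $e$. For $\xi=(w,q)\in D$,
write $\|\xi\|$ for this quantity when $e$ is the loop $x_q$ at $w$. Our estimates will
show that these numbers are finite, so that $S$ generates $H$.

\emph{The upper bound.} Edges of the maximal tree have $\|e\|=0$. By (R1), a noise loop
of depth $k$ has $\|e\|\leq29^k$. By (R2), the values of $\|e\|$ on the edges $t_r$ ending at
$w$ and at $wb$ differ by at most $28\cdot29^{|w|+1}$. So an edge $t_r$ of depth $k$ also
has $\|e\|\leq29^k$.

By (R3), a move in $D$ from a configuration of length at most $k$ changes $\|\xi\|$ by at
most $30\cdot29^k$. A terminating run from such a configuration has no repetitions, so it has
at most $|Q|(|A|+1)^k$ moves. Hence there is a constant $B\geq27\cdot29$ such that
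\begin{equation}\label{run}
\|\xi\|\leq\|(u,f)\|+B^k\quad\text{and}\quad\|(u,f)\|\leq\|\xi\|+B^k
\end{equation}
whenever $k\geq1$ and $\xi\in T_u$ has length at most $k$.

Let $w$ be the code of a rule $(u_0,u_1,u_2)$ with derivable premises and with all
$|u_i|\leq k$. Then $|w|\leq3k+3$ and $(w,p_i)\in T_{u_i}$. The cell (R4) at $w$, together
with \eqref{run}, gives
\[
\|(u_0,f)\|\leq4\max\bigl(\|(u_1,f)\|,\|(u_2,f)\|\bigr)+6B^{3k+3}.
\]
Since $\|(\eps,f)\|\leq1$, induction on height shows that
$\|(u,f)\|\leq5^k\cdot6B^{3k+3}$ if $c(u)\leq k$. Every derivable word of length at most
$n$ has cost at most $2s_\cR(n)$. So by \eqref{run}, every edge of depth at most $n$ has
$\|e\|\leq\exp(O(s_\cR(n)))$. Proposition~\ref{core}(1) now gives
\[
\disto HG(n)\leq3n\exp\bigl(O(s_\cR(3n))\bigr).
\]

\emph{The lower bound.} We first check that the distortion is at least exponential.
There is a homomorphism $\chi\colon G\to\mathbb Z$ which sends the letters of $A$ to $1$,
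each $t_r$ to $-1$, and the other generators to $0$. Fix $b\in A$, and suppose that
$b^ny_1b^{-n}$ has length $N$ in $S$. We get a path of length at most $2N$ in the Cayley
graph of $G$ along which $0\leq\chi\leq1$, so it stays at distance at least $n-1$ from
$b^n$. The word $b^ny_1b^{-n}$ is Dehn-reduced, so it is a quasigeodesic by
Proposition~\ref{block}(2). Thus $b^n$ lies at a uniformly bounded distance from a geodesic with the
same endpoints. By \eqref{logbound}, for large $n$ we have
\begin{equation}\label{atleastexp}
n=O\bigl(\log\disto HG(2n+1)\bigr).
\end{equation}

Now let $u$ be a derivable target with $|u|\leq n$, and let $N$ be the length of
$ux_fu^{-1}$ in $S$. Follow the loop $ux_fu^{-1}$ in $K$, and then follow backwards the loop given
by a shortest word in $S$ for the same element. The resulting loop $\gamma$ has trivial
label, length at most $2n+1+2N$, and depth at most $n$.

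Let $\omega$ be the $1$-cochain on $K$ which is $1$ on the loop $x_q$ at $w$ for each
$(w,q)\in T_u$, and is $0$ on all other edges. Since $u\neq\eps$, we have $\omega(\gamma)=1$.
The cochain vanishes on the boundary of every cell of type (R1), (R2) or (R3). By
Proposition~\ref{core}(2), it is therefore non-zero on the boundary of a cell (R4) at some
vertex $w$ with
\[
|w|\leq n+12\log(2n+1+2N)+2.
\]
This $w$ is the code of a rule $(u_0,u_1,u_2)$ with derivable premises, and $u$ is one of
the $u_i$. Targets are not premises. So $u=u_0$, and $c(u_i)\leq2|u_i|$ for $i=1,2$. It follows
that $c(u)\leq2|w|+1$. As $N\leq\disto HG(2n+1)$, we conclude from \eqref{atleastexp} that
$s_\cR(n)=O(\log\disto HG(2n+1))$.

\emph{Freeness.} Suppose that $\cR$ is unambiguous. Let $K_0$ be the graph formed by the
maximal tree and the edges which define $S$. We match the edges outside $K_0$ with the
$2$-cells of $K$.

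Match the loop $y_j$ at $wb$ with the cell (R1) for $b,j$ read from $w$. Match the edge $t_r$
ending at $wb$ with the cell (R2) for $r,b$ read from $w$. Each non-empty derivable word $u$ is
the conclusion of exactly one rule with derivable premises; let $w_u$ be its code. The cells
(R4) are exactly those at the vertices $w_u$. Root the tree $T_u$ at $(w_u,p_0)$, and match
the loop of this configuration with the cell (R4) at $w_u$. Root $T_\eps$ at $(\eps,f)$, whose
loop is in $K_0$. Match the loop of any other configuration in $D$ with the cell (R3) of the
first edge on its path to the root.

This matching is a bijection, and each edge occurs exactly once in the boundary of its cell.
Rank the noise loops first, by depth, and the edges $t_r$ next, by depth. Rank the loops of
configurations in the trees $T_u$ last, by the height of the derivation of $u$ and then by
distance from the root. This ranking is well-founded, and the other edges of a cell either lie
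in $K_0$ or rank below its matched edge. So $K$ is built from $K_0$ by successively adding a
new edge together with a $2$-cell which crosses it once. These steps do not change the
fundamental group. By Proposition~\ref{core}, $H\cong\pi_1(K_0)$ is free with basis $S$.
\end{proof}

\section{Distortion in arbitrary hyperbolic groups}

In this section we show that Theorem~\ref{realize} accounts for all distortion in hyperbolic
groups. The idea is that a word of length $N$ in the generators of $H$, if it is short in $G$,
can be split repeatedly into subwords whose lengths in $G$ are $O(\log N)$. These splittings
form a derivation.

Let $G$ be any hyperbolic group and $H$ a distorted finitely generated subgroup. Choose a finite
symmetric generating set of $G$ which contains a symmetric generating set $S$ of $H$, and let
triangles in the Cayley graph be $\kappa$-slim. The following gap is due to Gromov and Kapovich
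\cite[Proposition 2.6]{kap}. We include a proof because we need the bound at every scale.

\begin{lem}\label{gap}
For large $n$ we have $n=O(\log\disto HG(n))$.
\end{lem}

\begin{proof}
For $g\in H$, let $\rho(g)$ be the greatest distance from $H$ of a point on a geodesic from $1$ to
$g$. The function $\rho$ is unbounded, vanishes at $1$, and changes by at most $\kappa+1$ when $g$
is multiplied on the right by a letter of $S$. So its values have bounded gaps.

Let $p$ be a point which realizes $\rho=\rho(g)$. Move from $p$ along the geodesic a distance
$2\rho$ in each direction, stopping early at an endpoint, to reach $p_-$ and $p_+$. Join these to
nearest points of $H$, and join those by a shortest path with labels in $S$. We obtain a path from
$p_-$ to $p_+$ of length at most $2\rho+\disto HG(6\rho)$ which stays at distance at least $\rho-1$
from $p$. By \eqref{logbound}, $\rho-2\leq\kappa\log(2\rho+\disto HG(6\rho))$, and the lemma follows.
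\end{proof}

\begin{thm}\label{classify}
For a non-decreasing function $s$, the following are equivalent.
\begin{enumerate}
\item $s\asymp\log\disto HG$ for a distorted finitely generated subgroup $H$ of a hyperbolic group $G$.
\item The same holds with $G$ a $2$-dimensional CAT($-1$) group.
\item $s\asymp s_\cR$ for some system $\cR$.
\end{enumerate}
If $s$ is regular, then the relation in (1) and (2) may be replaced by $\exp(s)\simeq\disto HG$.
\end{thm}

\begin{proof}
Theorem~\ref{realize} shows that (3) implies (2), which implies (1). The last sentence follows
from \eqref{regular}. It remains to construct a system from $H\subset G$.

For words $g,g'$ in the generators of $G$, let $\langle g,g'\rangle$ be the word obtained by
writing a separator between them. It will express that $g\in Hg'H$. The targets are the words
$\langle g,\eps\rangle$. The rules are:
\begin{itemize}
\item[(a)] $(\langle g,g'\rangle,\eps,\eps)$, if $g=g'$ in $G$, or if $g\in S$ and $g'=\eps$;
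\item[(b)] $(\langle g,g''\rangle,\langle g,g'\rangle,\langle g',g''\rangle)$;
\item[(c)] $(\langle g,g'\rangle,\langle g'',\eps\rangle,\eps)$, if $g=g'g''$ or $g=g''g'$ in $G$.
\end{itemize}
Dehn's algorithm recognizes these in linear space. By induction, if $\langle g,g'\rangle$ has a
derivation of height $k$, then $g=h_1g'h_2$ with $h_i\in H$ and $|h_1|_H+|h_2|_H\leq2^k$. So a
derivable target $\langle g,\eps\rangle$ has $g\in H$ and cost at least $\log|g|_H$.

Conversely, let $g$ be a word of length at most $n$ which represents an element of $H$. If that
element is trivial, then (a) applies. Otherwise let $\sigma$ be a shortest word in $S$ for it, of
length $N$. We will derive $\langle g,\eps\rangle$ at cost $O(n+\log N)$. By Lemma~\ref{gap}, this
gives $s_\cR\asymp\log\disto HG$.

Put $L=\lceil\max(n,2\kappa\log N+5)\rceil$. We claim that a subword $\tau$ of $\sigma$ with
$|\tau|\geq2$ and $|\tau|_G\leq L$ splits into two non-empty subwords, each of length at most $L$ in
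$G$. If $|\tau|_G<L$, split off the first letter. If $|\tau|_G=L$, apply \eqref{logbound} to the
midpoint of a geodesic with the same endpoints as $\tau$. Some vertex of $\tau$ lies within
$\kappa\log N+2<L/2$ of this midpoint. That vertex is at distance less than $L$ from both endpoints,
and so it is neither of them. Split $\tau$ there.

Repeated splitting gives a binary tree with $N$ leaves. Label each vertex $z$ by a word $g_z$ of
length at most $L$ which represents its subword, using $g$ at the root. We may assume $N\geq 2$, as
otherwise (a) and (b) suffice, and we label the leaves by letters of $S$. The tree may be tall, so we
balance it by the method of Ruzzo \cite{ruzzo}.

Let $N_z$ be the number of leaves at or below $z$, and consider only derivations of width at most
$2L+1$. Let $U(k)$ be the height needed to derive all $\langle g_z,\eps\rangle$ with $N_z\leq k$. Let
$V(k)$ be the height needed to derive all $\langle g_z,g_{z'}\rangle$ with $z'$ at or below $z$ and
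$N_z-N_{z'}\leq k$. By (a), $U(1)=V(0)=1$.

If $N_z\geq2$, let $\nu$ be the lowest vertex at or below $z$ with $N_\nu>N_z/2$, and let $\nu',\nu''$
be its children. Rule (c) gives $\langle g_\nu,g_{\nu'}\rangle$ from $\langle g_{\nu''},\eps\rangle$.
Two uses of (b) combine this with $\langle g_z,g_\nu\rangle$ and $\langle g_{\nu'},\eps\rangle$ to give
$\langle g_z,\eps\rangle$. Hence
\[
U(k)\leq3+\max\bigl(U(\lfloor k/2\rfloor),V(\lfloor k/2\rfloor)\bigr)\qquad(k\geq2).
\]
If $d=N_z-N_{z'}\geq1$, let $\nu$ be the last vertex on the path from $z$ to $z'$ with
$N_z-N_\nu\leq d/2$. Let $\nu'$ be the next vertex on the path, and $\nu''$ the other child of $\nu$.
Then $N_{\nu'}-N_{z'}<d/2$ and $N_{\nu''}\leq d$. Again (c) gives $\langle g_\nu,g_{\nu'}\rangle$, and
(b) combines it with $\langle g_z,g_\nu\rangle$ and $\langle g_{\nu'},g_{z'}\rangle$. Hence
\[
V(k)\leq3+\max\bigl(U(k),V(\lfloor k/2\rfloor)\bigr)\qquad(k\geq1).
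\]
These inequalities give $U(N)=O(\log N)$, as required.
\end{proof}

\section{Distortion of free subgroups}

In this section we apply Theorem~\ref{realize} to deterministic machines, which give unambiguous
systems. The \emph{space function} $\spc_M(n)$ of a deterministic Turing machine $M$ is the larger of
$n$ and the greatest number of cells that $M$ visits on an accepted input of length at most $n$. The
machine need not halt on other inputs.

\begin{thm}\label{space}
For every deterministic Turing machine $M$ there is a $2$-dimensional CAT($-1$) group $G$ with a
finite rank free subgroup $F$ such that $\log\disto FG\asymp\spc_M$. In particular, if $s$ is regular
and $s(n)$ can be computed in space $O(s(n))$, then $\exp(s)$ is, up to $\simeq$, the distortion of
such a subgroup.
\end{thm}

\begin{proof}
Take new letters $*$ and $\#$. The targets are the words $*w$, where $w$ is an input word. The rules
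are $(\#^k,\eps,\eps)$ for $k\geq1$, and $(*w,\#^k,\eps)$ whenever $M$ accepts $w$ after visiting
exactly $k$ cells. They are decidable in linear space: simulate $M$ on $k$ cells, with a counter to
detect loops. The system is unambiguous and $c(*w)=\max(2,|w|+1,k)$, so its cost function is
$\asymp\spc_M$. Now apply Theorem~\ref{realize}. For the last statement, let $M$ compute $s(|w|)$, visit
that many cells and accept, and use \eqref{regular}.
\end{proof}

For example, let $T(n)\geq n$ be the time function of a nondeterministic machine. A deterministic machine can
try all its computations of length $k$ in space $O(k)$, for $k=1,2,\dots$, and visit $k$ or $k^3$ cells
when it first finds an accepting one. If $T^3$ is superadditive, then $T$ and $T^3$ are regular. So free
subgroups realize $2^{T}$, as well as the functions $2^{T^3}$ of \cite{DR2}.

The next two results use the following version of Savitch's argument. In any system, a depth-first search
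stores at most $k$ rules at a time when it looks for a derivation of cost at most $k$. Thus
\begin{equation}\label{search}
\text{whether $c(u)\leq k$ can be decided in space $O(k^2)$, for $k\geq|u|$.}
\end{equation}

\begin{cor}\label{square}
Let $H$ be a distorted finitely generated subgroup of a hyperbolic group $\Gamma$. Then there is a
$2$-dimensional CAT($-1$) group $G$ with a finite rank free subgroup $F$ such that
$\log\disto FG\asymp(\log\disto H\Gamma)^2$. If $\disto H\Gamma\simeq\exp^2(s)$ with $s$ regular, then
$\disto FG\simeq\disto H\Gamma$.
\end{cor}

\begin{proof}
Take $\cR$ from Theorem~\ref{classify}. Given a target $u$, let $M$ apply \eqref{search} for
$k=|u|,|u|+1,\dots$; on success it visits $k^2$ cells and accepts. Let $M$ also accept the $n$th power of a
new letter after visiting $n^2$ cells. Then $\spc_M\asymp s_\cR^2$, and Theorem~\ref{space} applies. If $s$
is regular, then so is $\exp(s)$, and $\exp(s)^2\asymp\exp(s)$. So the last statement follows from
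\eqref{regular}.
\end{proof}

\begin{thm}\label{exponents}
Let $j\geq1$ be an integer and $\alpha>0$ a real number, with $\alpha\geq1$ if $j=1$. The following are
equivalent.
\begin{enumerate}
\item $\exp^j(n^\alpha)\simeq\disto HG(n)$ for a finitely generated subgroup $H$ of a hyperbolic group $G$.
\item The same holds with $H$ free and $G$ a $2$-dimensional CAT($-1$) group.
\item Some algorithm, given $k$, finds a rational number within $1/k$ of $\alpha$ in space $\exp^j(O(k))$.
\end{enumerate}
\end{thm}

Condition (3) holds, for instance, for algebraic numbers and for $e$ and $\pi$. Lemma~\ref{gap} rules out
$j=1$ with $\alpha<1$.

\begin{proof}
The function $s(n)=\exp^{j-1}(n^\alpha)$ is regular. So a non-decreasing function $s'$ satisfies
$s'\asymp s$ if and only if $s(n/C)\leq s'(n)\leq s(Cn)$ for some $C$ and all large $n$, that is, if and
only if
\begin{equation}\label{slope}
\log^js'(n)=\alpha\log n+O(1).
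\end{equation}

Assume (1). By Theorem~\ref{classify}, some cost function $s_\cR$ satisfies \eqref{slope}. Fix an integer
$\beta>\alpha$. For large $n$ we have $s_\cR(n)\leq\exp^{j-1}(n^\beta)$. By applying \eqref{search} to all
targets of length at most $n$, we can therefore compute $s_\cR(n)$ in space $O(\exp^{j-1}(n^\beta)^2)$. Take
$n=2^{Ck}$, where $C$ is a sufficiently large fixed integer. Then $\lfloor\log^js_\cR(n)\rfloor/(Ck)$ is
within $1/k$ of $\alpha$, and the space used is $\exp^j(O(k))$. This is (3).

Assume (3), and fix a small rational $\eta>0$. On an input of large length $n$, let $M$ run the algorithm
with $k=\lfloor\eta\log n\rfloor$. If $\eta$ is small enough, this takes space at most
$\exp^{j-1}(n^{\alpha/2})$. From the resulting approximation $\alpha'$, it computes
$\ell=\lfloor\alpha'\lfloor\log n\rfloor\rfloor=\alpha\log n+O(1)$. It then visits $\exp^j(\ell)$ cells and
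accepts. The function $\spc_M$ satisfies \eqref{slope}, so Theorem~\ref{space} and \eqref{regular} give (2).
Finally, (2) implies (1).
\end{proof}

\section{Distortion higher than any computable function}

In this section we show that the greatest possible distortion is attained by a free subgroup of a CAT($-1$)
group. The idea is to apply Theorem~\ref{space} to a universal machine.

\begin{thm}\label{largest}
There is a $2$-dimensional CAT($-1$) group $G$ with a finite rank free subgroup $F$ such that:
\begin{enumerate}
\item $\disto FG$ eventually exceeds every computable function;
\item the membership problem for $F$ in $G$ is undecidable;
\item $\disto H\Gamma\preceq\disto FG$ for every finitely generated subgroup $H$ of every finitely presented
group $\Gamma$.
\end{enumerate}
\end{thm}

\begin{proof}
Enumerate the deterministic Turing machines with binary input. On input $0^i1w$, let $U$ simulate the $i$th
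machine on $w$, visiting at least as many cells, and accept if that machine does. Take $F\subset G$ from
Theorem~\ref{space} applied to $U$. If $M$ is the $i$th machine, then $\spc_M(n)\leq\spc_U(n+i+1)$. So for each
$M$ there is a constant $C$ such that
\begin{equation}\label{universal}
\spc_M(n)\leq C\log\disto FG(Cn)\qquad\text{for all large $n$.}
\end{equation}

For (1), let $\phi$ be computable and, without loss of generality, non-decreasing. Let $M$ visit $n\phi(n^2)$
cells and accept on each input of length $n$. Taking $n=\lfloor k/C\rfloor$ in \eqref{universal} gives
$\phi(k)\leq\log\disto FG(k)$ for large $k$.

For (2), recall that $G$ has solvable word problem. If membership in $F$ were decidable, we could list the
elements of $F$ of length at most $n$ in $G$, and find their lengths in $F$ by search. Then $\disto FG$ would be
computable, contrary to (1).

For (3), let $M$ take a word in the generators of $\Gamma$, coded in binary. It searches for a word in the
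generators of $H$ together with a proof that the two are equal in $\Gamma$, and accepts when it has written these
down. Then $\disto H\Gamma(n)\leq\spc_M(C'n)$ for some constant $C'$, and \eqref{universal} completes the proof.
\end{proof}

\end{document}
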